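\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\operatorname{\mathbb E}}
\newcommand{\ii}{\mathrm i}
\newcommand{\RNC}{\mathsf{RNC}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\tn}[1]{\lvert\!\lvert\!\lvert #1\rvert\!\rvert\!\rvert}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\mean}{mean}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\polylog}{polylog}
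\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks

\title{Fast parallel sampling under discrete isoperimetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\mu\propto e^H$ be a distribution on $\{\pm1\}^n$, where $H$ is a polynomial of bounded degree whose Hessian is bounded in operator norm on the cube. We prove that if $\mu$ satisfies a log-Sobolev inequality, then it can be sampled to total variation (TV) error $\varepsilon$ in $\log(n/\varepsilon)^{O(1)}$ parallel time on $(n/\varepsilon)^{O(1)}$ processors. The same holds under approximate tensorization of entropy, or under spectral independence for all external fields. We need no counting oracle, no Dobrushin-type condition, and no lower bound on the marginals.

As a consequence, mixed $p$-spin glasses at high temperature can be sampled, and their partition functions approximated, in $\RNC$. For $p\ge3$, earlier samplers with TV guarantees took polynomial parallel time. The main tool is a complex-valued substitute for a biased coin. It is a Lipschitz function of the bias, which makes Picard iteration converge, and it gives every holomorphic function the same expectation as the real coin does.
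\end{abstract}

\section{Introduction}

For many distributions on $\{\pm1\}^n$, a functional inequality guarantees that Glauber dynamics mixes after updating each coordinate only $O(\log n)$ times. These updates happen one after another, so the running time is still at least $n$. We ask whether the same inequality implies sampling in polylogarithmic time on polynomially many processors, that is, in $\RNC$.

In continuous space, Anari, Chewi, and Vuong~\cite{ACV24}, building on Shen and Lee~\cite{SL19}, gave a positive answer: a log-Sobolev inequality (LSI) and a bound on the operator norm of the Hessian of the log-density suffice. They also obtained discrete samplers, by way of a reduction from~\cite{AHLVXY23}. Those samplers need an oracle for the partition function under every external field. Determinants supply such an oracle in special cases. For most models, however, the only known efficient way to approximate the partition function is to sample first.

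We prove a discrete counterpart of the continuous theorem of~\cite{ACV24}. Its only input is the Hamiltonian.

\begin{theorem}[Informal main theorem]\label{thm:informal}
Let $\mu\propto e^H$ on $\{\pm1\}^n$, where $H$ is a multilinear polynomial of constant degree and $\norm{\nabla^2H(x)}\le\beta$ for all $x\in\{\pm1\}^n$. Suppose that $\mu$ satisfies an LSI with constant $\kappa$, normalized so that $\kappa=O(1)$ for the uniform distribution. Then $\mu$ can be sampled to TV error $\varepsilon$ in parallel time
\[
\kappa\beta^4\,\polylog(n\beta\kappa/\varepsilon)
\]
on $(n\beta\kappa/\varepsilon)^{O(1)}$ processors. Here $\beta,\kappa\ge1$.
\end{theorem}

The formal statement, which allows weaker and alternative forms of isoperimetry, is Theorem~\ref{thm:main}. Polynomial Hamiltonians of degree $p$ describe all positive binary Markov random fields whose interactions involve at most $p$ sites. The interaction hypergraph may be complete, and the external field is arbitrary.

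There are three earlier approaches to compare with.
\begin{itemize}
\item \emph{Bounded absolute influences.} Liu and Yin~\cite{LY22} simulate Glauber dynamics in polylogarithmic time per sweep when the Dobrushin influence matrix has bounded norm. That matrix records absolute values. In a mean-field spin glass its norm grows polynomially in $n$ at every fixed temperature, while cancellations keep the norm of the Hessian bounded.
\item \emph{Special structure.} Chen, Liu, Yin, and Zhang~\cite{CLYZ25} give an $\RNC$ sampler for quadratic Hamiltonians with interaction matrix of norm less than one. A quadratic interaction can be removed by an auxiliary Gaussian, and this device has no direct analogue in higher degree. For mixed $p$-spin models at high temperature, Lee~\cite{Lee24} obtained parallel time $\widetilde O(\sqrt n)$. Anari, Das, and Haqi~\cite{ADH26} improved this to $\widetilde O(n^{1/3})$, and reached polylogarithmic time for the weaker guarantee of normalized Wasserstein error. We reach polylogarithmic time in TV distance, and we do not use randomness of the coefficients.
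\item \emph{Counting oracles.} With access to conditional marginals, any distribution can be sampled in $\widetilde O(\sqrt n)$ rounds~\cite{AGR24,ABC25}. With access to the Laplace transform, a covariance bound under all tilts gives polylogarithmically many rounds~\cite{AHLVXY23,ACV24}. We assume neither oracle.
\end{itemize}

\subsection{Algorithm}

The outer loop, Algorithm~\ref{alg:main}, is block dynamics. Each step selects a random $1/\polylog(n)$ fraction of the coordinates and resamples them jointly. As Lee~\cite{Lee24} showed, isoperimetry makes such a chain mix in polylogarithmically many steps. The difficulty is to carry out one step, since a block still contains $n/\polylog(n)$ interacting spins.

\begin{algorithm}[t]
\caption{Parallel block dynamics (parameters are set in \S\ref{sec:guarantees})}\label{alg:main}
\begin{algorithmic}[1]
\State $x\gets\sign(\nabla H(0))$, with ties broken arbitrarily
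\For{$N$ steps}
\State with probability $1/2$ set $t\gets\delta$; otherwise draw $t$ uniformly from $[0,\delta]$
\State put each coordinate in $S$ independently with probability $t$
\State write $\mu(\cdot\mid x_{S^c})$ as a system of small, weakly coupled clusters (Proposition~\ref{prop:restriction})
\State resample $x_S$ by stochastic localization (Lemma~\ref{lem:SL}), computing means with Algorithm~\ref{alg:mean}
\EndFor
\State \Return $x$
\end{algorithmic}
\end{algorithm}

Following~\cite{AHLVXY23,ACV24}, we reduce sampling a block to estimating its mean under external fields. To estimate a mean, we run a Gibbs sampler on the block in which every random choice is replaced by a complex-valued one. In the simplest case, a $\{0,1\}$-valued coin with bias $a$ is replaced by the solution $z$ of
\begin{equation}\label{eq:coin}
z\,(1-1/z)^{a}=\omega,
\end{equation}
where $\omega$ is uniform on a large circle centered at $0$. The whole trajectory of the resulting complex chain is computed by Picard iteration, with all updates evaluated simultaneously in each round.

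\subsection{Analysis techniques}

It helps to see heuristically why Picard iteration fails with ordinary coins. Suppose that each bias is known up to an error $\gamma$. Then about a $\gamma$ fraction of the spins are wrong, so the root-mean-square error of the spins is $\sqrt\gamma$. An operator-norm bound on the Hessian only promises error $\beta\sqrt\gamma$ in the next round of biases. The recursion $\gamma\mapsto\beta\sqrt\gamma$ stalls at a positive value, however small $\beta$ is.

The solution of~\eqref{eq:coin} is Lipschitz in $a$, so the square root disappears. No bias is introduced in return. Logarithmic differentiation of~\eqref{eq:coin} and Cauchy's formula give, for holomorphic $f$,
\begin{equation}\label{eq:coinidentity}
\E f(z)=\frac1{2\pi\ii}\oint f(z)\,\frac{d\omega}{\omega}
=\frac1{2\pi\ii}\oint f(z)\Bigl(\frac{1-a}{z}+\frac{a}{z-1}\Bigr)dz=(1-a)f(0)+af(1).
\end{equation}
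If the final state of the chain is a holomorphic function of the outcome of one update, then that update can be switched from real to complex without changing the expected final state. We switch the updates one at a time.

Holomorphy requires the local fields to stay near the real axis, away from the poles of the logistic function. Their imaginary parts have mean zero by conjugation symmetry. They are also Lipschitz functions of the noise, with a small constant if the interaction is weak, so they concentrate.

It remains to make the interaction weak. We prove that, on a random block, a smooth polynomial splits into two parts. One acts within clusters of logarithmic size. The other has a Hessian of norm $1/\polylog(n)$, \emph{simultaneously for all configurations of the block}. A multivariate version of~\eqref{eq:coin} then updates one cluster at a time.

Representing a distribution by a complex random variable with the same holomorphic moments is an old idea in physics. It underlies the complex Langevin method~\cite{Par83} and the positive-$P$ representation~\cite{DG80}, and Salcedo~\cite{Sal16} studied a complex Gibbs sampler of this kind. Those methods address complex weights or quantum states. Here the target is an ordinary probability distribution, and the purpose of the complex representation is to gain Lipschitz dependence. Our restriction estimate is a tensor version of the random submatrix bounds in~\cite{RV07,Tro08} and uses similar tools.

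\begin{remark}
The bound on the degree is a real restriction of our proof. The algorithm evaluates polynomials at complex points, and bounded degree is what carries the Hessian bound from the cube to those points. We do not know whether Theorem~\ref{thm:informal} holds for every smooth $H$ given by an evaluation oracle. We have not tried to optimize the exponents.
\end{remark}

\subsection{Applications}

Anari, Jain, Koehler, Pham, and Vuong~\cite{AJKPV24} showed that Glauber dynamics mixes rapidly whenever the norm of the Hessian is below an absolute constant. For polynomial Hamiltonians, we place this whole regime in $\RNC$, for counting as well as sampling.

\begin{theorem}\label{thm:hightemp}
There is an absolute constant $\beta_*>0$ with the following property. Fix $p$, and let $H$ be a multilinear polynomial of degree at most $p$ with $\norm{\nabla^2H}\le\beta_*$ on $\{\pm1\}^n$. In time $\log(n/\varepsilon)^{O(1)}$ on $(n/\varepsilon)^{O(1)}$ processors, one can
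\begin{enumerate}
\item[(i)] sample from $\mu\propto e^H$ to TV error $\varepsilon$, and
\item[(ii)] estimate $\sum_xe^{H(x)}$ within a factor $e^{\pm\varepsilon}$, with probability at least $1-\varepsilon$.
\end{enumerate}
\end{theorem}

The principal example is the mixed $p$-spin model. For fixed $p$ and $\beta_2,\dots,\beta_p\ge0$, an arbitrary field $h\in\R^n$, and independent standard Gaussians $g_A$, its Hamiltonian is
\begin{equation}\label{eq:pspin}
H(x)=\langle h,x\rangle+\sum_{k=2}^p\frac{\beta_k}{n^{(k-1)/2}}\sum_{|A|=k}g_A\prod_{i\in A}x_i .
\end{equation}

\begin{corollary}\label{cor:pspin}
The following hold with probability at least $1-e^{-n}$ over the coefficients in~\eqref{eq:pspin}, for all $h$.
\begin{enumerate}
\item[(i)] If $\sum_k\beta_k$ is below a positive constant depending only on $p$, then both conclusions of Theorem~\ref{thm:hightemp} hold.
\item[(ii)] At any fixed $\beta_2,\dots,\beta_p$, if the Gibbs measure satisfies approximate tensorization of entropy with constant $\polylog(n)$, then it can be sampled to TV error $\varepsilon$ in time $\log(n/\varepsilon)^{O(1)}$ on $(n/\varepsilon)^{O(1)}$ processors.
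\end{enumerate}
\end{corollary}

For finite mixtures, part (ii) covers the temperature range in which~\cite{AJKPV24} establish approximate tensorization. It also applies to any future extension of that range.

\section{Preliminaries}

We write $\norm\cdot$ for the Euclidean norm of a real or complex vector and for the operator norm of a matrix. For a real random variable $X$, put $\norm X_{L^q}=(\E|X|^q)^{1/q}$. The degree bound $p\ge2$ is fixed, and $n\ge3$. The symbol $C_p$ denotes a constant depending only on $p$, whose value may change from line to line. Constants in $O(\cdot)$ may also depend on $p$. A \emph{$t$-random set} contains each element of $[n]$ independently with probability $t$. The tilt of a distribution $\pi$ by a vector $w$ is $\tau_w\pi(x)\propto e^{\langle w,x\rangle}\pi(x)$.

We work on a PRAM with real arithmetic, elementary functions, and uniform and Gaussian random numbers. The Hamiltonian is given by its coefficients.

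\subsection{Smooth polynomials}

\begin{definition}[Smoothness]
A real multilinear polynomial $H$ is \emph{$\beta$-smooth} if $\norm{\nabla^2H(x)}\le\beta$ for all $x\in\{\pm1\}^n$.
\end{definition}

The Hessian is itself multilinear, so the bound extends to $[-1,1]^n$ by convexity.

Let $F(u)=\sum_Ac_A\prod_{i\in A}u_i$. For $k\ge2$, its \emph{order-$k$ tensor} has entries $T_{i_1\dots i_k}=c_{\{i_1,\dots,i_k\}}$ when the indices are distinct, and $0$ otherwise. Contracting the last $k-2$ indices gives a matrix, and we measure $T$ by the largest norm of such a matrix:
\[
T(v_3,\dots,v_k)_{ij}=\sum_{i_3,\dots,i_k}T_{iji_3\dots i_k}\prod_{r=3}^k(v_r)_{i_r},
\qquad
\tn T=\sup_{v_3,\dots,v_k\in[-1,1]^n}\norm{T(v_3,\dots,v_k)}.
\]
Separating real and imaginary parts shows that $\norm{T(v_3,\dots,v_k)}\le2^k\tn T\prod_r\norm{v_r}_\infty$ for complex vectors. Restricting any index to a subset of $[n]$ does not increase $\tn T$.

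\subsection{Log-Sobolev inequalities and spectral independence}

Let $\mu$ be a positive distribution on $\{\pm1\}^n$. Write $\Ent f=\E_\mu[f\log(f/\E_\mu f)]$, and let $E_Sf=\E_\mu[f\mid x_{S^c}]$ be the average of $f$ over the coordinates in $S$. If $f=\nu/\mu$ is a density, then $\Ent f$ is the Kullback--Leibler divergence of $\nu$ from $\mu$.

\begin{definition}[Approximate tensorization]
We say that $\mu$ satisfies \emph{approximate tensorization of entropy} with constant $\kappa$ if, for all $f\ge0$,
\[
\Ent f\le\kappa\sum_{i=1}^n\E_\mu\Bigl[f\log\frac f{E_if}\Bigr].
\]
\end{definition}

The LSI with constant $\kappa$ is the inequality $\Ent f\le\kappa\sum_i\E_\mu\Var(\sqrt f\mid x_{-i})$. It implies approximate tensorization with the same constant, because $\Var\sqrt f\le\Ent f$ under any probability measure.

\begin{definition}[Spectral independence]
We say that $\mu$ is \emph{$c$-spectrally independent under all tilts} if $\cov(\tau_w\mu)\preceq c\,\diag(\cov(\tau_w\mu))$ for every $w\in\R^n$.
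\end{definition}

Encode $x$ by the $2n$ indicators $1\{x_i=\pm1\}$. Under this condition, their covariance is at most $c$ times the diagonal matrix of their means, under every tilt. This is $(1/c)$-fractional log-concavity in the sense of~\cite{AASV21}. The local-to-global theorem for entropic independence~\cite{AJKPV22} then states that, for an integer $1\le c\le n$ and a uniformly random set $S$ of size $s$,
\begin{equation}\label{eq:EI}
\E_S\Ent(E_Sf)\le\Bigl(1-\binom sc\Big/\binom nc\Bigr)\Ent f .
\end{equation}

\section{Parallel sampling guarantees}\label{sec:guarantees}

All parameters are determined by $\beta\ge1$ and an integer $\ell\ge\log n$. We always assume that $\ell$ exceeds a sufficiently large constant depending on $p$. Set
\begin{equation}\label{eq:params}
\delta=\beta^{-4}\ell^{-(12p+8)},\qquad
\eta=\ell^{-(2p+1)},\qquad
L=3\ell,\qquad
\rho=100L,\qquad
\Lambda=8\rho\sqrt L .
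\end{equation}

\subsection{Block dynamics}\label{sec:block}

\begin{theorem}\label{thm:main}
Let $H$ be a $\beta$-smooth multilinear polynomial of degree at most $p$, let $\mu\propto e^H$, and let $0<\varepsilon<1/2$. In either case below, Algorithm~\ref{alg:main} with a suitable $N$ outputs a sample within TV distance $\varepsilon$ of $\mu$, using $e^{O(\ell)}$ processors.
\begin{enumerate}
\item[(a)] The measure $\mu$ satisfies approximate tensorization of entropy with constant $\kappa\ge1$. Then $\ell=O(\log(n\beta\kappa/\varepsilon))$, and the parallel time is $\kappa\beta^4\ell^{O(1)}$.
\item[(b)] The measure $\mu$ is $c$-spectrally independent under all tilts, for a fixed integer $c\ge1$. Then $\ell=O(\log(n\beta/\varepsilon))$, and the parallel time is $\beta^{4c}\ell^{O(1)}$. Here the implied constants also depend on $c$.
\end{enumerate}
\end{theorem}

Let $P_t=\E_SE_S$, where $S$ is $t$-random. With exact resampling, a step of Algorithm~\ref{alg:main} acts on densities by
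\[
P=\frac12P_\delta+\frac1{2\delta}\int_0^\delta P_t\,dt .
\]
The first half of the next lemma is a variant of a theorem of Lee~\cite{Lee24}. Randomizing $t$ permits a short proof.

\begin{lemma}\label{lem:mixing}
For all $f\ge0$ we have $\Ent(Pf)\le(1-r)\Ent f$, where $r=\delta/(2\kappa)$ in case (a), and $r=\delta^c/2$ in case (b) with $n\ge c$.
\end{lemma}

The next two subsections implement one step of $P$. They use smoothness alone and make no isoperimetric assumption. Lemma~\ref{lem:mixing} and Theorem~\ref{thm:main} are proved in \S\ref{app:block}.

\subsection{Random restrictions}\label{sec:restriction}

\begin{definition}[Weakly coupled system]\label{def:weak}
Let $S\subseteq[n]$ be partitioned into \emph{clusters} $B_1,\dots,B_m$, each of size at most $L$. Write $u_b$ for the restriction of a vector $u$ to $B_b$. A \emph{weakly coupled system} is a distribution on $\{0,1\}^S$ presented as
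\[
\pi(u)\propto\exp\Bigl(\sum_{b=1}^mV_b(u_b)+R(u)\Bigr).
\]
Here each $V_b$ is an arbitrary real function, given by its table of values. The polynomial $R$ is real and multilinear, its monomials have degrees between $2$ and $p$, and each of its tensors satisfies $\tn T\le\eta$.
\end{definition}

Every tilt of a weakly coupled system is weakly coupled, since the tilt can be absorbed into the $V_b$. For $x\in\{\pm1\}^n$, let $x^u$ have coordinates $x_i(1-2u_i)$. Thus a Boolean vector $u$ indicates which spins to flip.

\begin{proposition}\label{prop:restriction}
Let $H$ be $\beta$-smooth of degree at most $p$. Fix any $x\in\{\pm1\}^n$, and let $S$ be $t$-random with $t\le\delta$. With probability at least $1-(p+1)e^{-2\ell}$, the distribution $\pi(u)\propto e^{H(x^u)}$ on $\{0,1\}^S$ is a weakly coupled system. Its presentation can be computed in time $\ell^{O(1)}$ on $e^{O(\ell)}$ processors.
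\end{proposition}

The proof is in \S\ref{app:restriction}.

\subsection{Weakly coupled systems}\label{sec:weak}

\begin{theorem}\label{thm:weak}
A weakly coupled system can be sampled to TV error $4e^{-2\ell}$ in time $\ell^{O(1)}$ on $e^{O(\ell)}$ processors.
\end{theorem}

\subsubsection{Algorithm}

We first extend the coin~\eqref{eq:coin} to a cluster of size $k\le L$. A \emph{table} is a function $\phi:\{0,1\}^k\to\C$, to be thought of as a list of log-weights.

\begin{lemma}[Complex resampling]\label{lem:die}
There is a holomorphic map $(\phi,\theta)\mapsto\Psi(\phi,\theta)\in\C^k$, defined for tables $\phi$ and vectors $\theta\in\C^k$ with $\norm{\Im\phi}_\infty<1/2$ and $\norm{\Im\theta}_\infty<1/2$, with the following properties.
\begin{enumerate}
\item[(i)] It is $2\pi$-periodic in each $\theta_j$, and $\norm{\Psi}_\infty\le2\rho$.
\item[(ii)] For real $\theta$, we have $\overline{\Psi(\phi,\theta)}=\Psi(\bar\phi,-\theta)$.
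\item[(iii)] If $\theta$ is uniform on $[0,2\pi]^k$ and $f$ is holomorphic on $\{\norm z_\infty<3\rho\}$, then
\[
\E_\theta f(\Psi(\phi,\theta))=\frac{\sum_ue^{\phi(u)}f(u)}{\sum_ue^{\phi(u)}} .
\]
\item[(iv)] For any constant $K$, it can be evaluated to accuracy $e^{-K\ell}$ in time $\ell^{O(1)}$ on $e^{O(\ell)}$ processors.
\end{enumerate}
\end{lemma}

For an arbitrary table and real $\theta$, define $\widetilde\Psi(\phi,\theta)$ by clipping the imaginary part of each entry of $\phi$ to $[-1/4,1/4]$ and then applying $\Psi$. Clipping is $1$-Lipschitz and commutes with conjugation. By (i) and Cauchy's estimate on discs of radius $1/4$, each coordinate of $\widetilde\Psi$ is $8\rho$-Lipschitz for the supremum norm. Hence
\begin{equation}\label{eq:dieLip}
\norm{\widetilde\Psi(\phi,\theta)-\widetilde\Psi(\phi',\theta')}\le\Lambda\bigl(\norm{\phi-\phi'}_\infty+\norm{\theta-\theta'}\bigr).
\end{equation}

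We update the clusters in the order $1,\dots,m$, and call this a \emph{sweep}. If $z$ holds the new values and $z'$ the old ones, the table for cluster $b$ is
\[
\phi_b(z,z')(u_b)=V_b(u_b)+R(z_{<b},u_b,z'_{>b})-R(z_{<b},0,z'_{>b}).
\]
For Boolean $z,z'$, drawing $u_b$ with probability proportional to $e^{\phi_b(z,z')(u_b)}$ is the Gibbs update for $\pi$. The \emph{complex chain} is defined by
\begin{equation}\label{eq:chain}
z^t_b=\widetilde\Psi\bigl(\phi_b(z^t,z^{t-1}),\theta^t_b\bigr),\qquad t=1,\dots,M,\quad b=1,\dots,m,
\end{equation}
where $M=12\ell$ and all angles are independent and uniform on $[0,2\pi]$. The right side involves only earlier updates, so~\eqref{eq:chain} has a unique solution for each $z^0$. Algorithm~\ref{alg:mean} approximates this solution in parallel.

\begin{algorithm}[t]
\caption{Estimating the mean of a weakly coupled system}\label{alg:mean}
\begin{algorithmic}[1]
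\For{$e^{O(\ell)}$ independent runs, in parallel}
\State draw all angles $\theta^t_b$, and set $z^0,z^1,\dots,z^M\gets0$
\For{$O(\ell)$ rounds}
\State $z_b^t\gets\widetilde\Psi(\phi_b(z^t,z^{t-1}),\theta_b^t)$, simultaneously for all $t\ge1$ and all $b$
\EndFor
\EndFor
\State \Return the average of $\Re z^M$ over the runs
\end{algorithmic}
\end{algorithm}

\subsubsection{Analysis}

\begin{proposition}\label{prop:mean}
For every weakly coupled system $\pi$:
\begin{enumerate}
\item[(i)] the complex chain started at $z^0=0$ satisfies $\norm{\E z^M-\mean(\pi)}\le e^{-11\ell}$;
\item[(ii)] $\cov(\pi)\preceq O(\ell^2)\,I$;
\item[(iii)] Algorithm~\ref{alg:mean} estimates $\mean(\pi)$ to Euclidean error $e^{-10\ell}/2$ with probability at least $1-e^{-20\ell}$, in time $\ell^{O(1)}$ on $e^{O(\ell)}$ processors.
\end{enumerate}
\end{proposition}

Means are converted into samples by the reduction of~\cite{AHLVXY23,ACV24}. We include a proof of the following version, because our estimates are randomized and our covariance bound is not constant.

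\begin{lemma}\label{lem:SL}
Let $\pi$ be a distribution on $\{\pm1\}^d$, with $d\le e^\ell$. Suppose that $\cov(\tau_w\pi)\preceq\Gamma I$ for all $w$, where $\Gamma\le e^\ell$ is a positive integer. Suppose also that an oracle, on each query $w$, returns $\mean(\tau_w\pi)$ to Euclidean error $e^{-10\ell}$ with probability at least $1-e^{-20\ell}$. Then $\pi$ can be sampled to TV error $4e^{-2\ell}$ using $O(\Gamma\ell^2)$ rounds of $e^{O(\ell)}$ queries. Each round takes $O(\ell)$ additional time on $e^{O(\ell)}$ processors.
\end{lemma}

Theorem~\ref{thm:weak} follows by passing from $u$ to $1-2u$ and applying Lemma~\ref{lem:SL} with $\Gamma=O(\ell^2)$. Both hypotheses of the lemma come from Proposition~\ref{prop:mean}, applied to the tilts of $\pi$. The remaining proofs for this subsection are in \S\ref{app:weak}.

\section{Implications for spin glasses and approximate counting}

We use the following spectral gap theorem from~\cite{AJKPV24}. There are absolute constants $\beta_*\in(0,1]$ and $c_*$ such that, whenever $H$ is $\beta_*$-smooth, the measure $\mu\propto e^H$ satisfies
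\begin{equation}\label{eq:gap}
\Var_\mu f\le c_*\sum_i\E_\mu\Var(f\mid x_{-i})\qquad\text{for all }f.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:hightemp}]
Tilting does not change the Hessian, so~\eqref{eq:gap} holds for every $\tau_w\mu$. For $f(x)=\langle a,x\rangle$, its right side is at most $c_*\sum_ia_i^2\Var(x_i)$. Thus $\mu$ is $\lceil c_*\rceil$-spectrally independent under all tilts. Part (i) follows from Theorem~\ref{thm:main}(b) with $\beta=1$.

For (ii), write $H=H_0+H_1$, where $H_0$ is the affine part. Taylor's theorem gives $|H_1|\le n/2$ on the cube. Let $\mu_s$ and $Z_s$ be the Gibbs measure and partition function of $H_0+sH_1$. Then $Z_0$ is an explicit product, and
\[
\log Z_1-\log Z_0=\int_0^1\E_{\mu_s}H_1\,ds .
\]
The integrand is nondecreasing and lies in $[-n/2,n/2]$. A Riemann sum with $\lceil2n/\varepsilon\rceil$ points therefore has error at most $\varepsilon/2$. Part (i) applies to each $\mu_s$. Draw $(n/\varepsilon)^{O(1)}$ samples at each point, all in parallel and each with TV error $\varepsilon/(4n)$. By Hoeffding's inequality, with probability at least $1-\varepsilon$ every empirical mean is within $\varepsilon/2$ of the integrand.
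\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pspin}]
Fix $x\in\{\pm1\}^n$ and a unit vector $v$. Then $v^\top\nabla^2H(x)v$ is a centered Gaussian. By Cauchy--Schwarz, its variance is at most
\[
\sum_{k=2}^p\frac{\beta_k^2}{n^{k-1}}\sum_{|A|=k}k^2\sum_{\substack{i,j\in A\\ i\ne j}}v_i^2v_j^2\le\frac{p^2}{n}\sum_k\beta_k^2 .
\]
Take a union bound over all $x$ and over a $1/4$-net of the sphere of size at most $9^n$. With probability at least $1-e^{-n}$, the Hamiltonian is $(C_p\sum_k\beta_k)$-smooth. This event does not involve $h$. Now apply Theorem~\ref{thm:hightemp} for (i) and Theorem~\ref{thm:main}(a) for (ii).
\end{proof}

\appendix

\section{Proofs for block dynamics}\label{app:block}

\begin{proof}[Proof of Lemma~\ref{lem:mixing}]
Put $e(S)=\Ent f-\Ent(E_Sf)$. This is nondecreasing in $S$ and vanishes at $\emptyset$. Let $\varphi(t)=\E e(S)$ for a $t$-random $S$. Convexity of entropy gives
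\begin{equation}\label{eq:Ptupper}
\Ent(P_tf)\le\Ent f-\varphi(t).
\end{equation}
In case (b), the identity $\E\binom{|S|}c=\binom nc\delta^c$ and~\eqref{eq:EI} give $\varphi(\delta)\ge\delta^c\Ent f$. The claim then follows from~\eqref{eq:Ptupper} and convexity.

In case (a), the functional $g\mapsto\E_\mu[g\log(g/E_ig)]=\Ent g-\Ent(E_ig)$ is convex, by joint convexity of $(a,b)\mapsto a\log(a/b)$. Also $\Ent(E_iE_Sf)\ge\Ent(E_{S\cup\{i\}}f)$, since $E_{S\cup\{i\}}E_iE_S=E_{S\cup\{i\}}$. Approximate tensorization, applied to $P_tf$, therefore gives
\[
\Ent(P_tf)\le\kappa\sum_i\E_S\bigl[e(S\cup\{i\})-e(S)\bigr]=\kappa(1-t)\varphi'(t)\le\kappa\varphi'(t).
\]
Integrate over $[0,\delta]$ and combine with~\eqref{eq:Ptupper} to get
\[
\Ent(Pf)\le\frac12\bigl(\Ent f-\varphi(\delta)\bigr)+\frac12\min\Bigl\{\Ent f,\ \frac\kappa\delta\varphi(\delta)\Bigr\}.
\]
Since $\kappa\ge\delta$, the right side is largest when $\varphi(\delta)=(\delta/\kappa)\Ent f$. Its value there is $(1-\delta/(2\kappa))\Ent f$.
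\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In case (b) we may assume $n\ge c$, replacing $c$ by $n$ otherwise: every distribution on the cube is $n$-spectrally independent under all tilts.

By Taylor's theorem, $|H(x)-H(0)-\langle\nabla H(0),x\rangle|\le\beta n/2$ on the cube. The starting point maximizes the linear term, so its probability is at least $2^{-n}e^{-\beta n}$. The initial divergence is thus at most $2\beta n$. Take
\[
N=\bigl\lceil r^{-1}\log(4\beta n/\varepsilon^2)\bigr\rceil,
\]
with $r$ as in Lemma~\ref{lem:mixing}. By Pinsker's inequality, the exact chain is within $\varepsilon/2$ of $\mu$ after $N$ steps.

By Proposition~\ref{prop:restriction} and Theorem~\ref{thm:weak}, one step from any state is implemented with TV error at most $(p+5)e^{-2\ell}\le e^{-\ell}$. The algorithm need not test the tensor bounds. It skips the step if a cluster is too large, and otherwise runs for the prescribed number of rounds.

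The total error is at most $\varepsilon/2+Ne^{-\ell}$. We have $N\le\kappa\beta^4\ell^{O(1)}$ in case (a) and $N\le\beta^{4c}\ell^{O(1)}$ in case (b). Taking $\ell$ to be a large enough multiple of the stated logarithm makes $Ne^{-\ell}\le\varepsilon/2$. Each step takes time $\ell^{O(1)}$ on $e^{O(\ell)}$ processors.
\end{proof}

\section{Proofs for random restrictions}\label{app:restriction}

We begin with two estimates for random sums. Let $\chi_i$ be independent Bernoulli$(\delta)$ variables, let $\epsilon_i$ be independent uniform signs, and put $\xi_i=\epsilon_i\chi_i$.

\begin{lemma}\label{lem:oneslot}
Let $A_1,\dots,A_n$ lie in a finite-dimensional real normed space, and suppose that $\norm{\sum_iv_iA_i}\le b$ for all $v\in[-1,1]^n$. Let $q\ge\log n$ and $X=\norm{\sum_i\xi_iA_i}$. Then
\begin{equation}\label{eq:supsign}
\Bigl\lVert\,\sup_{v\in[-1,1]^n}\bigl\lVert\textstyle\sum_i\chi_iv_iA_i\bigr\rVert\,\Bigr\rVert_{L^q}\le\delta b+4\norm X_{L^q}.
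\end{equation}
If the $A_i$ are $n\times n$ matrices with the operator norm, then, for an absolute constant $C$,
\begin{equation}\label{eq:bernstein}
\norm X_{L^q}\le C\bigl(b\sqrt{\delta q}+q\max_i\norm{A_i}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $y$ range over the dual unit ball. The hypothesis says that $\sum_i|y(A_i)|\le b$. The supremum in~\eqref{eq:supsign} equals
\[
\sup_y\sum_i\chi_i|y(A_i)|\le\delta b+\sup_y\Bigl|\sum_i(\chi_i-\delta)|y(A_i)|\Bigr|.
\]
Symmetrization replaces $\chi_i-\delta$ by $\epsilon_i\chi_i$ at the cost of a factor $2$ in $L^q$. Conditionally on $\chi$, the contraction principle~\cite[Theorem 4.12]{LT91} removes the inner absolute values at the cost of another factor $2$. This proves~\eqref{eq:supsign}.

For matrices, $\sum_iA_iA_i^\top=\E[(\sum_i\epsilon_iA_i)(\sum_i\epsilon_iA_i)^\top]$ has norm at most $b^2$, and so does $\sum_iA_i^\top A_i$. With $a=\max_i\norm{A_i}$, the matrix Bernstein inequality~\cite{Tro12} gives
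\[
\Pr[X\ge s]\le2n\exp\Bigl(-\frac{s^2}{2\delta b^2+2as/3}\Bigr).
\]
Integrating this tail bound proves~\eqref{eq:bernstein}.
\end{proof}

\begin{lemma}\label{lem:tensor}
Let $T$ be a tensor of order $k$, with $2\le k\le p$, that vanishes whenever two indices coincide. Suppose that $\tn T\le b$ and that all entries have absolute value at most $\alpha$. Let $T_S$ be its restriction to a $\delta$-random set $S$. Then, for $q\ge\log n$,
\[
\bigl\lVert\,\tn{T_S}\,\bigr\rVert_{L^q}\le C_p\,q^p\bigl(b\sqrt\delta+\alpha\bigr).
\]
\end{lemma}

\begin{proof}
\emph{Decoupling.} Color $[n]$ uniformly at random with $k$ colors, and call the color classes $I_1,\dots,I_k$. Since $T$ is supported on distinct indices,
\[
T_S=k^k\,\E_I\,T_{(S\cap I_1)\times\dots\times(S\cap I_k)}.
\]
Let $S_1,\dots,S_k$ be independent $\delta$-random sets. For a fixed coloring, $(S\cap I_j)_j$ has the same law as $(S_j\cap I_j)_j$. Restriction does not increase the norm, so it suffices to bound the $L^q$ norm of $\tn{T_{S_1\times\dots\times S_k}}$.

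Define the matrix-valued multilinear form
\[
Q(v_1,\dots,v_k)=\diag(v_1)\,T(v_3,\dots,v_k)\,\diag(v_2).
\]
Its norm is at most $b$ when all arguments lie in $[-1,1]^n$. Moreover, $\tn{T_{S_1\times\dots\times S_k}}$ is the supremum of $\norm{Q(v_1,\dots,v_k)}$ over $v_j\in[-1,1]^{S_j}$.

\emph{Removing the supremum.} Let $\xi^j$ consist of independent uniform signs on $S_j$ and zeros elsewhere. Put
\[
X_j=\sup\bigl\{\norm{Q(\xi^1,\dots,\xi^j,v_{j+1},\dots,v_k)}:v_r\in[-1,1]^{S_r}\text{ for }r>j\bigr\}.
\]
Condition on $\xi^1,\dots,\xi^{j-1}$ and $S_{j+1},\dots,S_k$. Apply~\eqref{eq:supsign} to $A_i=Q(\xi^1,\dots,\xi^{j-1},e_i,\cdot)$, viewed as a multilinear form in the remaining arguments and normed by the supremum above. Removing the conditioning by Minkowski's inequality gives $\norm{X_{j-1}}_{L^q}\le\delta b+4\norm{X_j}_{L^q}$. Hence
\[
\norm{X_0}_{L^q}\le C_p\bigl(\delta b+\norm{X_k}_{L^q}\bigr).
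\]

\emph{Bounding the random matrix.} Let
\[
N_j=\max_{i_1,\dots,i_j}\bigl\lVert\,\norm{Q(e_{i_1},\dots,e_{i_j},\xi^{j+1},\dots,\xi^k)}\,\bigr\rVert_{L^q}.
\]
Then $N_0=\norm{X_k}_{L^q}$ and $N_k\le\alpha$. Apply~\eqref{eq:bernstein} to $\xi^{j+1}$, conditionally on the later vectors. The $L^q$ norm of a maximum of $n$ variables is at most $n^{1/q}\le e$ times the largest of their $L^q$ norms. Therefore $N_j\le C(b\sqrt{\delta q}+eqN_{j+1})$. Iterating $k$ times finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:restriction}]
Write $F(u)=H(x^u)=\sum_Ac_A\prod_{i\in A}u_i$, and let $T^{(k)}$ be its order-$k$ tensor. On $[0,1]^n$ we have $\norm{\nabla^2F}\le4\beta$.

\emph{Tensor norms.} Take $v_3,\dots,v_k\in[0,1]^n$. The matrix $T^{(k)}(v_3,\dots,v_k)$ is the coefficient of $s_3\cdots s_k$ in $\nabla^2F(\sum_rs_rv_r)$. This polynomial has degree at most $p$ and norm at most $4\beta$ on $[0,1/p]^{k-2}$. By interpolation on a grid in that box, its coefficients have norm at most $C_p\beta$. Splitting general vectors into positive and negative parts gives $\tn{T^{(k)}}\le C_p\beta$.

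For independent uniform sign vectors $\epsilon^3,\dots,\epsilon^k$,
\[
\sum_{i_2,\dots,i_k}\bigl(T^{(k)}_{ii_2\dots i_k}\bigr)^2=\E\norm{T^{(k)}(\epsilon^3,\dots,\epsilon^k)e_i}^2\le C_p\beta^2 .
\]
Consequently, for every $i$,
\begin{equation}\label{eq:energy}
\sum_{A\ni i,\ |A|\ge2}c_A^2\le C_p\beta^2 .
\end{equation}

\emph{Large coefficients.} Put $\alpha=\ell^{-(3p+2)}$, so that $\sqrt\delta=\alpha^2/\beta^2$. Call a set $A$ with $|A|\ge2$ \emph{large} if $|c_A|>\alpha$, and \emph{small} otherwise. Join two coordinates if a large set contains both. This graph depends on $x$ but not on $S$. By~\eqref{eq:energy}, its maximum degree is at most $D=C_p\beta^2/\alpha^2=C_p\delta^{-1/2}$.

The clusters will be the connected components of the subgraph induced by $S$. A graph of maximum degree $D$ has at most $n(eD)^L$ connected vertex sets of size $L$. The probability that some cluster has more than $L$ elements is thus at most $n(eD\delta)^L\le ne^{-L}\le e^{-2\ell}$. Each large set contained in $S$ lies within one cluster. We put the large terms and the linear terms into the functions $V_b$.

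\emph{Small coefficients.} Let $R$ be the sum of the small terms with $A\subseteq S$. By~\eqref{eq:energy}, the large coefficients involving any given $i$ have absolute sum at most $C_p\beta^2/\alpha$. The norm of a symmetric matrix is at most its largest absolute row sum, so the large part of $T^{(k)}$ has $\tn\cdot\le C_p\beta^2/\alpha$. By the triangle inequality, the small part has $\tn\cdot\le b:=C_p\beta^2/\alpha$. Its entries are at most $\alpha$ in absolute value, and $b\sqrt\delta=C_p\alpha$.

Couple $S$ to be a subset of a $\delta$-random set. Apply Lemma~\ref{lem:tensor} with $q=2\ell$, followed by Markov's inequality. Outside an event of probability $pe^{-2\ell}$, every tensor of $R$ has norm at most
\[
C_p\,\ell^p\alpha=C_p\,\ell^{-(2p+2)}\le\eta .
\]

Finally, the coefficients $c_A$, the connected components, and the tables $V_b$ can all be computed in time $\ell^{O(1)}$ on $n^{O(p)}2^L=e^{O(\ell)}$ processors.
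\end{proof}

\section{Proofs for weakly coupled systems}\label{app:weak}

\subsection{Complex resampling}

\begin{proof}[Proof of Lemma~\ref{lem:die}]
\emph{One coordinate.} For complex numbers $a,\omega$ with $|a|<2$ and $|\omega|>40$, consider
\[
G(z)=\omega\exp\bigl(-a\log(1-1/z)\bigr)
\]
on the disc $|z-\omega|\le3$, using the principal logarithm. There $|\log(1-1/z)|\le1/(|\omega|-4)$. Since $e^s-1\le s/(1-s)$ for $0\le s<1$,
\[
|G(z)-\omega|\le\frac{2|\omega|}{|\omega|-6}<3,
\qquad
|G'(z)|=\frac{|a|\,|G(z)|}{|z|\,|z-1|}\le\frac{2(|\omega|+3)}{(|\omega|-3)(|\omega|-4)}<\frac1{10}.
\]
Thus $G$ has a unique fixed point $\psi(a,\omega)$ in the disc, and this point solves~\eqref{eq:coin}. The function $\psi$ is holomorphic, being the uniform limit of the iterates of $G$ started at $\omega$. It also commutes with conjugation.

Fix $a$ and let $\omega=\rho e^{\ii\theta}$ go once around its circle. Then $z=\psi(a,\omega)$ traces a closed curve $\gamma_a$ that stays within distance $3$ of $\omega$. This curve winds once around both $0$ and $1$. Logarithmic differentiation of~\eqref{eq:coin} shows that, for any continuous function $g$ on the curve,
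\begin{equation}\label{eq:contour}
\E_\theta\,g\bigl(\psi(a,\rho e^{\ii\theta})\bigr)=\frac1{2\pi\ii}\oint_{\gamma_a}g(z)\Bigl(\frac{1-a}z+\frac a{z-1}\Bigr)dz .
\end{equation}

\emph{Several coordinates.} Define $\Psi(\phi,\theta)=(z_1,\dots,z_k)$ recursively by
\[
W_j(u)=e^{\phi(u)}\prod_{i\le j}\Bigl(1-\frac{u_i}{z_i}\Bigr)^{-1},\qquad
\nu_j(u)=\frac{W_j(u)}{\sum_{v}W_j(v)},
\]
\[
a_j=\sum_u\nu_{j-1}(u)\,u_j,\qquad z_j=\psi(a_j,\rho e^{\ii\theta_j}).
\]
We check by induction that this is well defined. Since $|\Im\theta_i|<1/2$, we have $0.6\rho\le|\rho e^{\ii\theta_i}|\le1.65\rho$. Hence $57L\le|z_i|\le2\rho$ for each coordinate already constructed. Each factor in the product has argument at most $1/(56L)$ in absolute value. All the numbers $W_{j-1}(u)$ therefore have argument at most $1/2+1/56<\pi/3$ in absolute value. It follows that
\[
\Bigl|\sum_uW_{j-1}(u)\Bigr|>\frac12\sum_u|W_{j-1}(u)|,
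\]
so $\nu_{j-1}$ is defined and $|a_j|<2$. The same argument covers $\nu_k$. Holomorphy and properties (i) and (ii) are now immediate from the construction.

For (iii), let
\[
X_j=\sum_u\nu_j(u)\,f(z_1,\dots,z_j,u_{j+1},\dots,u_k).
\]
Then $X_k=f(\Psi(\phi,\theta))$, and $X_0$ is the claimed expectation. The definition of $\nu_j$ can be rewritten as
\[
\nu_j(u)\,\Bigl(\frac{1-a_j}{z_j}+\frac{a_j}{z_j-1}\Bigr)=\frac{\nu_{j-1}(u)}{z_j-u_j}.
\]
Condition on $\theta_1,\dots,\theta_{j-1}$. By~\eqref{eq:contour} and Cauchy's formula,
\[
\E_{\theta_j}X_j=\sum_u\nu_{j-1}(u)\,\frac1{2\pi\ii}\oint_{\gamma_{a_j}}\frac{f(z_1,\dots,z_{j-1},z,u_{j+1},\dots,u_k)}{z-u_j}\,dz=X_{j-1}.
\]
This proves (iii).

For (iv), each of the $k$ stages requires sums of $2^k$ terms and $O(\ell)$ iterations of $G$. The bounds on the arguments remain below $\pi/3$ if the earlier $z_i$ range over discs of radius $4$ about $\rho e^{\ii\theta_i}$. On those discs, $z_j$ is holomorphic and stays within $3$ of $\rho e^{\ii\theta_j}$. By Cauchy's estimate, it is an $O(1)$-Lipschitz function of $(z_1,\dots,z_{j-1})$ on the discs of radius $3$, for the supremum norm. Evaluation errors thus grow by at most $e^{O(L)}$ over all stages, and $O(\ell)$ iterations per stage suffice.
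\end{proof}

\subsection{The complex chain}

For a family of tables $\phi=(\phi_b)_b$, put $\norm\phi^2=\sum_b\norm{\phi_b}_\infty^2$. Different clusters evaluate $R$ at different points during a sweep, so the following estimate needs more than a bound on a single Hessian.

\begin{lemma}\label{lem:sweep}
There is a number $\lambda$ with $\lambda\Lambda\le1/\ell$ such that
\[
\norm{\phi(z,z')-\phi(y,y')}\le\lambda\bigl(\norm{z-y}+\norm{z'-y'}\bigr)
\]
for all $z,z',y,y'\in\C^S$ of supremum norm at most $3\rho$.
\end{lemma}

\begin{proof}
Let $b(i)$ be the index of the cluster containing $i$. For $u\in[0,1]^S$, define a vector $g=g(z,u,z')$ by
\[
g_i=\partial_iR\bigl(z_{<b(i)},u_{b(i)},z'_{>b(i)}\bigr).
\]
Write $v^<=z$, $v^==u$ and $v^>=z'$. The $j$th coordinate of the point at which $\partial_iR$ is evaluated is
\[
\sum_{*\in\{<,=,>\}}1\{b(j)*b(i)\}\,v^*_j .
\]
Each condition $b(j)*b(i)$ says that $b(j)-b(i)$ lies in an interval $I_*$ of at most $n$ integers. Hence
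\[
1\{b(j)*b(i)\}=\int_0^1\sigma_*(s)\,e^{2\pi\ii s(b(j)-b(i))}\,ds,
\qquad
\sigma_*(s)=\sum_{d\in I_*}e^{-2\pi\ii sd}.
\]
The usual estimate for the Dirichlet kernel gives $\int_0^1|\sigma_*|=O(\log n)$.

Let $D_s$ be the diagonal unitary matrix with entries $e^{2\pi\ii sb(j)}$. The contribution to $g$ of the order-$k$ tensor $T$ of $R$ is
\[
\frac1{(k-1)!}\sum_{*_2,\dots,*_k}\int_{[0,1]^{k-1}}\Bigl(\prod_{r=2}^k\sigma_{*_r}(s_r)\Bigr)\,
D_{-(s_2+\dots+s_k)}\,T(D_{s_3}v^{*_3},\dots,D_{s_k}v^{*_k})\,D_{s_2}v^{*_2}\,ds .
\]
The vector $T(v_3,\dots,v_k)v_2$ is symmetric and multilinear in $v_2,\dots,v_k$. Its norm is at most $C_p\eta\norm{v_2}\prod_{r\ge3}\norm{v_r}_\infty$. Changing one argument at a time therefore gives
\begin{equation}\label{eq:gLip}
\norm{g(z,u,z')-g(y,u,y')}\le C_p\,\eta\,\rho^{p-2}(\log n)^{p-1}\bigl(\norm{z-y}+\norm{z'-y'}\bigr).
\end{equation}

For each $b$, choose $u_b\in\{0,1\}^{B_b}$ at which the tables $\phi_b(z,z')$ and $\phi_b(y,y')$ differ most. Assemble these choices into one vector $u$. We have
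\[
\phi_b(z,z')(u_b)=V_b(u_b)+\int_0^1\sum_{i\in B_b}u_i\,g_i(z,su,z')\,ds .
\]
By Cauchy--Schwarz within each cluster, the claimed inequality holds with $\lambda$ equal to $\sqrt L$ times the constant in~\eqref{eq:gLip}. By~\eqref{eq:params}, $\lambda\Lambda\le C_p\eta\,\ell^{2p-1}=C_p\ell^{-2}\le1/\ell$.
\end{proof}

The next lemma is the central step. It compares the complex chain with the ordinary Gibbs sampler.

\begin{lemma}\label{lem:hybrid}
If $z^0\sim\pi$ is independent of the angles, then $\norm{\E z^M-\mean(\pi)}\le e^{-\Omega(\ell^2)}$.
\end{lemma}

\begin{proof}
Number the $Mm$ updates in chronological order. In \emph{hybrid $s$}, the first $s$ updates are ordinary Gibbs updates and the rest follow~\eqref{eq:chain}. Hybrid $0$ is the complex chain. In hybrid $Mm$ the final state has law $\pi$, because each Gibbs update preserves $\pi$. Since $Mm=e^{O(\ell)}$, it suffices to show that the expected final states of hybrids $s-1$ and $s$ differ by $e^{-\Omega(\ell^2)}$.

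Condition on $z^0$ and on the first $s-1$ updates. These have the same law in both hybrids, and all their values are Boolean. Let $\zeta$ be the value written by update $s$. We allow $\zeta$ to range over the polydisc $\mathcal D=\{\norm\zeta_\infty<3\rho\}$. Let $\theta$ collect the angles of the updates after $s$. Write $Z(\zeta,\theta)$ for the values produced by these later updates, and $\Phi(\zeta,\theta)$ for their tables before clipping.

\emph{Stability.} Compare two choices of $(\zeta,\theta)$, and denote differences by $\Delta$. Each state $z^t$ enters the tables of at most two sweeps. Lemma~\ref{lem:sweep} and~\eqref{eq:dieLip} give
\[
\norm{\Delta\Phi}\le2\lambda\bigl(\norm{\Delta\zeta}+\norm{\Delta Z}\bigr),
\qquad
\norm{\Delta Z}\le\Lambda\bigl(\norm{\Delta\Phi}+\norm{\Delta\theta}\bigr).
\]
Since $2\lambda\Lambda\le1/2$, it follows that
\begin{equation}\label{eq:stability}
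\norm{\Delta\Phi}\le4\lambda\norm{\Delta\zeta}+4\lambda\Lambda\norm{\Delta\theta}.
\end{equation}

\emph{The tables stay nearly real.} First take $\zeta=0$. Then every value up to update $s$ is real. The polynomial $R$ and the functions $V_b$ are real, so Lemma~\ref{lem:die}(ii) and induction over the updates give $\Phi(0,-\theta)=\overline{\Phi(0,\theta)}$. The angles $\theta$ and $-\theta$ have the same law modulo $2\pi$. Every entry of $\Im\Phi(0,\theta)$ thus has mean zero.

By~\eqref{eq:stability}, each such entry is a $(4/\ell)$-Lipschitz function of $\theta$. A uniform angle is a $\sqrt{2\pi}$-Lipschitz image of a standard Gaussian, through the Gaussian distribution function. By Gaussian concentration, each entry exceeds $1/8$ in absolute value with probability $e^{-\Omega(\ell^2)}$. There are at most $Mm2^L=e^{O(\ell)}$ entries. Hence the event
\[
\mathcal G=\{\text{every entry of }\Im\Phi(0,\theta)\text{ lies in }[-1/8,1/8]\}
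\]
has probability $1-e^{-\Omega(\ell^2)}$.

Every $\zeta\in\mathcal D$ satisfies $\norm\zeta\le3\rho\sqrt L\le\Lambda$. By~\eqref{eq:stability}, replacing $0$ by $\zeta$ changes each table entry by at most $4\lambda\Lambda\le1/8$. So on $\mathcal G$, clipping has no effect on any later update, for any $\zeta\in\mathcal D$.

\emph{Switching update $s$.} Fix $\theta\in\mathcal G$. By the last paragraph, the final state is a composition of holomorphic maps of $\zeta\in\mathcal D$. The table for update $s$ is real, and the randomness of that update is independent of $\theta$. By Lemma~\ref{lem:die}(iii), the expected final state is the same whether $\zeta$ is drawn by the Gibbs rule or by $\Psi$.

For $\theta\notin\mathcal G$, the final states of both hybrids have norm at most $2\rho\sqrt n$. Their expectations therefore differ by at most $4\rho\sqrt n\,\Pr[\mathcal G^c]=e^{-\Omega(\ell^2)}$.
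\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mean}]
Run the complex chains for $\pi$ and for a tilt $\tau_w\pi$ with the same angles, from possibly different Boolean states. The tilt adds $\langle w_b,u_b\rangle$ to table $b$, a perturbation of norm at most $\sqrt L\norm w$ per sweep. Since $\lambda\Lambda\le1/4$, Lemma~\ref{lem:sweep} and~\eqref{eq:dieLip} give
\[
\norm{\Delta z^t}\le\tfrac14\bigl(\norm{\Delta z^t}+\norm{\Delta z^{t-1}}\bigr)+\Lambda\sqrt L\,\norm w .
\]
Iterating this inequality yields
\begin{equation}\label{eq:forget}
\norm{\Delta z^M}\le3^{-M}\norm{\Delta z^0}+2\Lambda\sqrt L\,\norm w .
\end{equation}

(i) Take $w=0$, and compare the start $0$ with a start drawn from $\pi$. The final states differ by at most $3^{-12\ell}\sqrt n\le e^{-12\ell}$. Now use Lemma~\ref{lem:hybrid}.

(ii) Start both chains at $0$, and apply (i) to both $\pi$ and $\tau_w\pi$. By~\eqref{eq:forget},
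\[
\norm{\mean(\tau_w\pi)-\mean(\pi)}\le2\Lambda\sqrt L\,\norm w+2e^{-11\ell}.
\]
Let $v$ be a unit vector. The function $s\mapsto\langle v,\mean(\tau_{sv}\pi)\rangle$ has derivative $v^\top\cov(\pi)v$ at $0$. Its second derivative is a third central moment of $\langle v,u\rangle$, so it is at most $n^{3/2}$ in absolute value. Taking $w=n^{-3/2}v$ gives
\[
v^\top\cov(\pi)v\le2\Lambda\sqrt L+2n^{3/2}e^{-11\ell}+\tfrac12=O(\ell^2).
\]

(iii) One round of Algorithm~\ref{alg:mean} maps the set of trajectories of supremum norm at most $2\rho$ into itself. It is a contraction in the Euclidean norm, with factor $2\lambda\Lambda\le1/2$, and its fixed point is the complex chain. So $O(\ell)$ rounds compute $z^M$ to accuracy $e^{-11\ell}$. This remains true with the evaluation errors of Lemma~\ref{lem:die}(iv), for a large enough $K$.

Each coordinate of $\Re z^M$ is at most $2\rho$ in absolute value. By Hoeffding's inequality, the average of $e^{O(\ell)}$ independent copies is within $e^{-11\ell}$ of its expectation in Euclidean norm, with probability at least $1-e^{-20\ell}$. Together with (i), the error is at most $3e^{-11\ell}\le e^{-10\ell}/2$. Each round evaluates $R$ at $e^{O(\ell)}$ points and then applies $\widetilde\Psi$, which gives the stated cost.
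\end{proof}

\subsection{From means to samples}

\begin{proof}[Proof of Lemma~\ref{lem:SL}]
Put $\mathfrak m(y)=\mean(\tau_y\pi)$. This map is $\Gamma$-Lipschitz, and $\norm{\mathfrak m}\le\sqrt d$. We use the standard description of stochastic localization~\cite{Eld13,EM22}: the solution of
\[
dY_t=\mathfrak m(Y_t)\,dt+dW_t,\qquad Y_0=0,
\]
has the same law as the process $tX+W_t$, where $X\sim\pi$ is independent of the Brownian motion $W$. In particular, $\sign(Y_{6\ell})$ is within TV distance $de^{-3\ell}\le e^{-2\ell}$ of $\pi$.

\emph{Discretization.} Let $J=\lceil e^{8\ell}\rceil$ and $h=1/(2\Gamma J)$. Consider the Euler chain
\[
y_{j+1}=y_j+h\,\mathfrak m(y_j)+\sqrt h\,g_j,
\]
with independent standard Gaussian vectors $g_j$. For $|t-s|\le h$, we have $\E\norm{Y_t-Y_s}^2\le2hd$. By Girsanov's theorem, the divergence of the law of $Y_{6\ell}$ from that of the Euler chain at time $6\ell$ is at most $6\ell\Gamma^2hd\le3\ell e^{-6\ell}$. Their TV distance is therefore at most $e^{-2\ell}$.

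\emph{Picard iteration.} Split the Euler chain into $12\Gamma\ell$ windows of $J$ steps. Consider one window, with a given start $y_0$. Write $\gamma=e^{-10\ell}$, and suppose for now that every oracle answer $\widehat{\mathfrak m}$ has error at most $\gamma$.

Draw $g_0,\dots,g_{J-2}$. Begin with the path that has this noise and no drift. Then repeat the update
\[
\hat y_j\gets y_0+\sum_{i<j}\bigl(h\,\widehat{\mathfrak m}(\hat y_i)+\sqrt h\,g_i\bigr),
\]
simultaneously for all $j\le J-1$. Each repetition takes one round of queries and a prefix sum. The error $e=\max_j\norm{\hat y_j-y_j}$ is initially at most $\sqrt d$. One repetition replaces it by at most $Jh(\Gamma e+\gamma)\le(e+\gamma)/2$. After $O(\ell)$ repetitions it is at most $2\gamma$.

End the window at $\hat y_{J-1}+h\,\widehat{\mathfrak m}(\hat y_{J-1})+\sqrt h\,g_{J-1}$, using a fresh Gaussian $g_{J-1}$. Conditionally on all earlier randomness, this point and $y_J$ are Gaussians with covariance $hI$, and their means differ by at most $4\gamma$. Their TV distance is at most $4\gamma/\sqrt h\le4e^{-5\ell}$. The sum over all windows is at most $e^{-2\ell}$.

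Finally, there are at most $e^{11\ell}$ queries. For the analysis, replace each inaccurate answer by the exact mean. This justifies the supposition above, and it changes the execution with probability at most $e^{-9\ell}$. The four errors add up to at most $4e^{-2\ell}$.
\end{proof}

\end{document}
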